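\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[Theo]{Definition}
\theoremstyle{remark}
\newtheorem{Rema}[Theo]{Remark}
\newtheorem*{remas}{Remarks}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniqueness from rest for the stratified N.-S. system]
{Non-uniqueness from rest for the axisymmetric stratified Navier-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the unforced stratified Navier-Stokes (Boussinesq) system in $\RR^3$ with positive viscosity and positive diffusivity. We first show that, when these two coefficients are equal, the zero datum gives rise to infinitely many global solutions which are smooth for $t>0$ and whose velocity is in the Leray class and satisfies the energy equality. The same holds for every smooth, compactly supported, axisymmetric datum without swirl that has a mirror symmetry. These solutions obey the scale-invariant $L^p$ bounds up to a factor $|\log t|^5$, and they are continuous in $H^s\times H^{s-2}$ for every $s<\frac12$. We then show that some loss is unavoidable: for arbitrary positive coefficients and without any symmetry, uniqueness holds as soon as the density stays bounded in $L^1$.
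\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

Our object of study is the stratified Navier-Stokes system, also called the Boussinesq system,
\begin{equation}\label{B}
\left\{\begin{array}{l}
\partial_t v+v\cdot\nabla v-\nu\Delta v+\nabla p=\rho\,e_z,\qquad (t,x)\in\RR_+\times\RR^3,\\
\partial_t\rho+v\cdot\nabla\rho-\kappa\Delta\rho=0,\\
\operatorname{div}v=0,\\
(v,\rho)_{|t=0}=(v^0,\rho^0).
\end{array}\right.
\end{equation}
The unknowns are the velocity $v$, the pressure $p$ and the density (or temperature) variation $\rho$, and $e_z=(0,0,1)$. The viscosity $\nu$ and the diffusivity $\kappa$ are positive. There is no external force.

For $\rho=0$ one recovers the Navier-Stokes equations, for which Leray \cite{Le} constructed global solutions of finite energy and finite dissipation. A Leray solution issued from a smooth datum agrees with the classical solution as long as the latter exists \cite{Se}. Every known example of non-uniqueness therefore gives something up. The solutions produced by convex integration \cite{BV,CL} are not Leray solutions. Those of Cheskidov, Dai and Palasek \cite{CDP} start from smooth data and are smooth for positive times, but their energy is unbounded near the initial time. Albritton, Bru\'e and Colombo \cite{ABC} use a singular force. The unforced examples of \cite{HWY,HQSZ} start from a singular datum.

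We shall work in the class of flows where the Cauchy problem is best understood. Write $x=(x_1,x_2,z)$ and $r=(x_1^2+x_2^2)^{1/2}$, and let $(e_r,e_\theta,e_z)$ be the cylindrical frame.

\begin{defi}
A pair $(v,\rho)$ is \emph{axisymmetric without swirl} if
$$v=v^r(r,z)e_r+v^z(r,z)e_z,\qquad \rho=\rho(r,z).$$
It is \emph{mirror symmetric} if, in addition, $v^r$ is even in $z$ while $v^z$ and $\rho$ are odd in $z$.
\end{defi}

For an axisymmetric flow without swirl, $\operatorname{curl}v=r\zeta\,e_\theta$ with $r\zeta=\partial_zv^r-\partial_rv^z$, and
\begin{equation}\label{zeta}
\partial_t\zeta+v\cdot\nabla\zeta-\nu\Big(\Delta+\frac2r\partial_r\Big)\zeta=-\frac{\partial_r\rho}{r}.
\end{equation}
When $\rho=0$, the maximum principle for \eqref{zeta} gives global regularity \cite{La,UY}. After the work of Abidi, Hmidi and Keraani \cite{AHK}, Hmidi and Rousset extended this to the stratified system, both with viscosity \cite{HR1} and without it \cite{HR2}. Sulaiman \cite{Su} then obtained a unique global solution in $H^s\times H^{s-2}$, $s>\frac52$, with bounds independent of $\nu$, and justified the inviscid limit.

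Later work has lowered the regularity toward the threshold set by the scaling
\begin{equation}\label{scal}
(v,\rho)\longmapsto\big(\lambda v(\lambda^2t,\lambda x),\lambda^3\rho(\lambda^2t,\lambda x)\big).
\end{equation}
The critical Sobolev index is $s=\frac12$, and the critical Lebesgue space is $L^3\times L^1$. Uniqueness criteria in critical spaces are proved in \cite{BH,BM}. Hanachi, Houamed and Zerguine \cite{HHZ1,HHZ2} treat critical axisymmetric data, including finite measures with small atomic parts. On the supercritical side, Chen and Yin \cite{CY} construct non-unique weak solutions in the spirit of \cite{CL}.

The question addressed here is whether a smooth datum still determines the solution when the velocity is a Leray solution and the density is only slightly supercritical. We use the following notion of solution.

\begin{defi}\label{defsol}
A solution of the equations in \eqref{B} is \emph{classical} on a time interval $I$ if $v\in\mathcal C(I;H^k)$ and $\rho\in\mathcal C(I;H^k\cap L^1)$ for every $k$. It is a \emph{regular Leray solution} on $[0,T]$ with datum $(v^0,\rho^0)$ if it is classical on $(0,T]$, if $\rho\in L^1(0,T;L^1\cap L^2)$, and if
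$$v(t)\to v^0\ \text{ in }L^2,\qquad \rho(t)\to\rho^0\ \text{ in }\mathcal D'\qquad\text{as }t\to0.$$
\end{defi}

Such a pair solves \eqref{B} in the sense of distributions up to $t=0$. Its velocity belongs to $\mathcal C([0,T];L^2)\cap L^2(0,T;H^1)$ and satisfies
\begin{equation}\label{energy}
\frac12\|v(t)\|_{L^2}^2+\nu\int_0^t\|\nabla v\|_{L^2}^2\,d\tau=\frac12\|v^0\|_{L^2}^2+\int_0^t\!\!\int_{\RR^3}\rho\,v^z\,dx\,d\tau .
\end{equation}
Our main result shows that these solutions are not unique, even for a fluid at rest.

\begin{Theo}\label{theo1}
Let $\nu=\kappa>0$. Let $(v^0,\rho^0)$ be smooth, compactly supported, axisymmetric without swirl and mirror symmetric, with $\operatorname{div}v^0=0$; for instance $(v^0,\rho^0)=(0,0)$. Then \eqref{B} has infinitely many global regular Leray solutions with this datum. They have the symmetries of the datum, and
$$(v,\rho)\in\mathcal C\big(\RR_+;H^s\times H^{s-2}\big)\qquad\text{for every }s<\tfrac12 .$$
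For each of them there is $C>0$ such that, for all small $t>0$,
\begin{align*}
\|v(t)\|_{L^p}&\le C+C|\log t|^5\,t^{-\frac12(1-\frac3p)}, &&2\le p\le\infty,\\
\|\rho(t)\|_{L^p}&\le C|\log t|^5\,t^{-\frac32(1-\frac1p)}, &&1\le p\le\infty .
\end{align*}
\end{Theo}

The powers of $t$ are those dictated by \eqref{scal}. The second result shows that the logarithm cannot be removed. It needs neither symmetry nor smallness.

\begin{Theo}\label{theo2}
Let $\nu,\kappa>0$. Let $(\bar v,\bar\rho)$ be a classical solution on $[0,T]$, and let $(v,\rho)$ be a regular Leray solution on $[0,T]$ with the same datum. If $\sup_{0<t\le T}\|\rho(t)\|_{L^1}<\infty$, then $(v,\rho)=(\bar v,\bar\rho)$.
\end{Theo}

\begin{remas}
$(1)$ To our knowledge, Theorem \ref{theo1} is the first example of non-uniqueness for the unforced, fully dissipative system \eqref{B} in which the datum is smooth and the velocity is a Leray solution. For the Navier-Stokes equations, weak-strong uniqueness rules out such an example on the lifespan of the classical solution.

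$(2)$ The velocities belong to $L^q_{\rm loc}(\RR_+;L^p)$ whenever $p\ge2$ and $\frac2q+\frac3p>1$, that is, throughout the range below the Ladyzhenskaya-Prodi-Serrin line.

$(3)$ The solutions are obtained as limits of classical solutions whose data converge to $(v^0,\rho^0)$ in $H^s\times H^{s-2}$ for all $s<\frac12$. Hence the classical solution map is discontinuous at $(v^0,\rho^0)$ from these spaces into the space of distributions.

$(4)$ The density does not attain its datum in $L^2$. It cannot, since this would give uniqueness at once by \eqref{stab} below. The proof of Theorem \ref{theo1} uses both the equality $\nu=\kappa$ and the mirror symmetry, and we do not know how to remove either. We also do not know the optimal power of the logarithm.
\end{remas}

Let us describe the proof for the zero datum and $\nu=\kappa=1$. As observed by Hmidi and Rousset \cite{HR1}, the function $\Gamma=\zeta-\rho/2$ then satisfies
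\begin{equation}\label{Gamma}
\partial_t\Gamma+v\cdot\nabla\Gamma-\Big(\Delta+\frac2r\partial_r\Big)\Gamma=0 .
\end{equation}
We take $\Gamma=0$, so that $\zeta=\rho/2$, and we choose $\rho$ odd in $z$ and nonnegative for $z>0$. The flow then consists of a warm vortex ring, which rises, and its cold mirror image, which sinks. The $L^1$ norm of $\rho$ is scale invariant, and it decreases only through cancellation on the plane $z=0$. When this norm is large, the two rings leave the plane faster than diffusion can cancel them.

Formally, for a slender flow the mass per unit height solves the viscous Burgers equation. That equation has the explicit solution
$$-2\,\partial_z\log\big(1+t^{-1/2}e^{-z^2/4t}\big),$$
an N-wave with zero initial datum whose $L^1$ norm grows like $\log(1/t)$ as $t\to0$. Solutions of this type underlie the non-uniqueness theorem of Dix \cite{Di} for the Burgers equation.

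We do not justify the slender approximation, which may well fail. Instead we retain one inequality from it. A localized virial identity shows that, up to an error $O(\mu^{34/35})$, a large mass $\mu$ loses at most $C\mu^{4/5}$ per unit of $\log t$. Read backward in time, this suggests the growth $|\log t|^5$. We then start classical solutions at times $t_0\to0$ and select their initial mass by a shooting argument. The resulting solutions stay below this growth rate and still carry a fixed positive mass at a fixed time. Their limit is the required solution.

The identities behind the virial estimate are known in the theory of the axisymmetric Euler equations; see Chae and Imanuvilov \cite{CI} and Choi and Jeong \cite{CJ}. Theorem \ref{theo2} rests on the opposite effect: when the mass is bounded, Nash's method \cite{Na} shows that a fixed fraction of it cancels on each dyadic time interval.

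Section \ref{S2} gathers the tools, and Section \ref{S3} contains the virial estimates. Theorems \ref{theo1} and \ref{theo2} are proved in Sections \ref{S4} and \ref{S5}.

\section{Tools and preliminary estimates}\label{S2}

\subsection{Notation}
We write $X\lesssim Y$ when $X\le CY$. The constants are absolute unless a dependence is stated, and $C_0$ denotes a constant depending only on $(v^0,\rho^0)$. All Lebesgue norms are taken on $\RR^3$. We set
$$Q=\{(r,z):r>0,\ z>0\},$$
and the symbol $\iint$ denotes integration over $Q$, or over the indicated part of $Q$, with respect to $dr\,dz$.

\subsection{Classical solutions and the Biot-Savart law}
We use the following consequence of \cite[Theorem 1.2]{HR1} and of the propagation of higher regularity noted there.

\begin{prop}\label{gwp}
Let $\nu=\kappa=1$. Let $(v^0,\rho^0)$ be axisymmetric without swirl and belong to $H^k$ for every $k$, with $\operatorname{div}v^0=0$ and $\rho^0\in L^1$. Then \eqref{B} has a unique classical solution on $\RR_+$, and this solution is axisymmetric without swirl.
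\end{prop}

By uniqueness, mirror symmetry is preserved. For any two classical solutions, and any $\nu,\kappa>0$, the energy method gives
\begin{equation}\label{stab}
\begin{aligned}
\frac{d}{dt}\|v-\bar v\|_{L^2}&\le\|\nabla\bar v\|_{L^\infty}\|v-\bar v\|_{L^2}+\|\rho-\bar\rho\|_{L^2},\\
\frac{d}{dt}\|\rho-\bar\rho\|_{L^2}&\le\|\nabla\bar\rho\|_{L^\infty}\|v-\bar v\|_{L^2}.
\end{aligned}
\end{equation}

For an axisymmetric function $f$, we denote by $V[f]$ the divergence-free field with vorticity $rf\,e_\theta$ given by the Biot-Savart law.

\begin{lem}\label{BS}
If $f\in L^1\cap L^\infty$ is axisymmetric and $r^2f\in L^1$, then
\begin{align*}
\|V[f]\|_{L^2}&\lesssim\|f\|_{L^\infty}^{1/6}\|f\|_{L^1}^{1/3}\|r^2f\|_{L^1}^{1/2},\\
\|\nabla V[f]\|_{L^2}&\lesssim\|f\|_{L^\infty}^{1/2}\|r^2f\|_{L^1}^{1/2},\\
\|V[f]\|_{L^\infty}&\lesssim\|f\|_{L^\infty}^{1/2}\|f\|_{L^1}^{1/4}\|r^2f\|_{L^1}^{1/4}.
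\end{align*}
\end{lem}

\begin{proof}
The first two bounds follow by H\"older's inequality from $\|V[f]\|_{L^2}\lesssim\|rf\|_{L^{6/5}}$ and $\|\nabla V[f]\|_{L^2}=\|rf\|_{L^2}$. The third is due to Feng and \v Sver\'ak \cite{FS}; see also \cite[Proposition 2.6]{GS}.
\end{proof}

\subsection{Estimates for a transport-diffusion equation}
Let $v$ be smooth, bounded and divergence-free, and consider
\begin{equation}\label{TD}
\partial_tf+v\cdot\nabla f-\kappa\Delta f=S .
\end{equation}
For $\tau<t$ and $1\le p\le\infty$ we have $\|f(t)\|_{L^p}\le\|f(\tau)\|_{L^p}+\int_\tau^t\|S\|_{L^p}$. When $S=0$, positivity and the integral of $f$ are preserved, and Nash's estimate \cite{Na}
\begin{equation}\label{nash}
\|f(t)\|_{L^p}\lesssim\big(\kappa(t-\tau)\big)^{-\frac32(1-\frac1p)}\|f(\tau)\|_{L^1}
\end{equation}
holds with a constant independent of $v$.

The $L^p$ norms of a solution of \eqref{Gamma} are also nonincreasing \cite{UY,HR1}. On axisymmetric functions, $\Delta+\frac2r\partial_r$ is the Laplacian of $\RR^5$. Hence solutions of \eqref{Gamma}, like those of \eqref{TD} with $S=0$, decay rapidly in space when their data are smooth and compactly supported. This justifies the integrations by parts below.

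The next lemma is needed only for Theorem \ref{theo2}. Its proof is Nash's argument for the lower bound on the heat kernel.

\begin{lem}\label{overlap}
Let $v=v_1+v_2$ be smooth, bounded and divergence-free on $[0,1]\times\RR^3$, with $\|v_1(t)\|_{L^\infty}+\|v_2(t)\|_{L^2}\le B$. Let $f_1,f_2$ solve \eqref{TD} with $S=0$, their initial data being bounded probability densities supported in $\{|x|\le R\}$. Then
$$\int_{\RR^3}\min\big(f_1(1,x),f_2(1,x)\big)\,dx\ge c(B,R,\kappa)>0 .$$
\end{lem}

\begin{proof}
In this proof the constants depend on $B,R,\kappa$. Let $f$ be either solution, let $\langle x\rangle=(1+|x|^2)^{1/2}$, and let $\gamma$ be the standard Gaussian measure. By \eqref{nash},
$$\frac d{dt}\int\langle x\rangle f\,dx\le3\kappa+B+B\|f\|_{L^2}\le Ct^{-3/4}.$$
Thus half of the mass stays in a fixed ball. For $\frac12\le t\le1$ we also have $f\le C$, and therefore $\gamma(\{f(t)\ge c_1\})\ge c_2$ for some $c_1,c_2>0$.

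For $0<\delta\le1$, put $\ell=\log(f+\delta)$ and $G=\int\ell\,d\gamma$. Since $\partial_t\ell+v\cdot\nabla\ell=\kappa\Delta\ell+\kappa|\nabla\ell|^2$, the Gaussian Poincar\'e inequality gives, on $[\frac12,1]$,
\begin{align*}
G'&=\kappa\int|\nabla\ell|^2d\gamma+\int(\kappa x-v)\cdot\nabla\ell\,d\gamma\\
&\ge\frac\kappa2\int(\ell-G)^2d\gamma-C\ \ge\ \frac{\kappa c_2}2(\log c_1-G)_+^2-C .
\end{align*}
This Riccati inequality yields $G(1)\ge-C$, independently of $G(\frac12)$ and of $\delta$. As $\ell\le C$, Chebyshev's inequality provides $C'>0$, independent of $\delta$, such that $\gamma(\{\ell(1)\le-C'\})\le\frac13$.

Choose $\delta=e^{-C'}/2$. Then $f_1(1)\ge\delta$ and $f_2(1)\ge\delta$ on a common set of Gaussian measure at least $\frac13$. The Lebesgue measure of this set is at least $\frac13$ as well.
\end{proof}

\section{Virial estimates}\label{S3}

In this section $f$ is smooth, rapidly decreasing, axisymmetric, odd in $z$, and nonnegative for $z>0$. We write
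$$u=V[f],\qquad \omega=rf=\partial_zu^r-\partial_ru^z,\qquad U(z)=u^z(0,z),$$
and
$$m=\iint\omega,\qquad P=\iint r^2\omega,\qquad Z=\iint z\,\omega .$$
Note that $\omega\ge0$ on $Q$, that $u^z=0$ on $\{z=0\}$, and that $\|f\|_{L^1}=4\pi m$ and $\|r^2f\|_{L^1}=4\pi P$.

\begin{lem}\label{ident}
If $a=a(z)$ is a bounded $\mathcal C^1$ function with bounded derivative, then
\begin{align}
\iint a\,u^z\omega&=\frac12\int_0^\infty a\,U^2\,dz+\iint a\,\frac{(u^r)^2}{r}-\iint a'\,u^ru^z,\label{id1}\\
\iint r\,u^r\omega&=-\frac12\int_0^\infty r\,u^r(r,0)^2\,dr\le0 .\label{id2}
\end{align}
\end{lem}

\begin{proof}
Using $\partial_ru^r+u^r/r+\partial_zu^z=0$, we find
\begin{align*}
u^z\omega&=\partial_z(u^ru^z)+\tfrac12\partial_r\big((u^r)^2-(u^z)^2\big)+(u^r)^2/r,\\
r\,u^r\omega&=\tfrac12\partial_z\big(r(u^r)^2-r(u^z)^2\big)-\partial_r(r\,u^ru^z).
\end{align*}
We multiply the first identity by $a$ and integrate both over $Q$. The formulas follow because $u^r=0$ on $\{r=0\}$, $u^z=0$ on $\{z=0\}$, and $u=O(|x|^{-2})$ at infinity.
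\end{proof}

The first term on the right of \eqref{id1} is the Burgers flux. The next lemma shows that it controls the mass located near the origin, except for the part very close to the symmetry plane.

\begin{lem}\label{axis}
For $L>0$, set
$$W_L=\iint_{\{r\le L\}}e^{-\frac{3z}{2L}}\min\Big(1,\frac zr\Big)\,\omega .$$
Then
$$W_L^2\lesssim L\int_0^\infty\sech^2(z/L)\,U(z)^2\,dz .$$
\end{lem}

\begin{proof}
On the axis, the Biot-Savart law and the oddness of $f$ give, for $z>0$,
$$U(z)=\int_0^\infty\!\!\int_0^\infty k(z;r,y)\,\omega(r,y)\,dr\,dy,$$
where
$$k(z;r,y)=\frac{r^2}2\Big[\big(r^2+(z-y)^2\big)^{-\frac32}-\big(r^2+(z+y)^2\big)^{-\frac32}\Big]\ge0 .$$
Let $y+\frac r2\le z\le y+r$ and $d=r^2+(z-y)^2$. Then $r^2\le d\le2r^2$, and
$$r^2+(z+y)^2=d+4zy\ge d\,(1+y/r).$$
Consequently $k\gtrsim r^{-1}\min(1,y/r)$ for these values of $z$. If $r\le L$, we also have $e^{-3z/2L}\gtrsim e^{-3y/2L}$ there. Integrating in $z$, we obtain
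$$W_L\lesssim\int_0^\infty e^{-\frac{3z}{2L}}\,U(z)\,dz .$$
We conclude by the Cauchy-Schwarz inequality, since $e^{-3\xi/2}\le e^{-\xi/2}\sech\xi$ for $\xi\ge0$.
\end{proof}

Assume from now on that $f$ depends on time and solves
\begin{equation}\label{feq}
\partial_tf+(V[f]+b)\cdot\nabla f-\Delta f=0 .
\end{equation}
Here $b$ is a smooth, bounded, divergence-free field, axisymmetric without swirl and mirror symmetric. Put $v=u+b$. On the plane $\{z=0\}$ we have $f=0$, $v^z=0$ and $\partial_zf\ge0$. Hence, for a smooth axisymmetric weight $\chi\ge0$ of polynomial growth,
\begin{equation}\label{weight}
\frac d{dt}\iint\chi\,\omega\le\iint(\partial_t\chi+v\cdot\nabla\chi+\Delta\chi)\,\omega ,
\end{equation}
with equality when $\chi$ vanishes on that plane. Taking $\chi=1$, $r^2$ and $z$, and using \eqref{id2}, we get
\begin{equation}\label{moments}
m'\le0,\qquad P'\le4m+2\|b\|_{L^\infty}(mP)^{1/2},\qquad Z'\le\|v\|_{L^\infty}\,m .
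\end{equation}

The following proposition is the key estimate of the paper. The quantity $Y$ measures the mass lying above the height $\mu^{2/5}\sqrt t$. The first inequality says that $Y$ can only decrease slowly. The second says that $Y$ accounts for almost all the mass whenever the flux is small.

\begin{prop}\label{virial}
Let $\mu\ge1$ and $C_*\ge1$. Assume that on an interval $I\subset(0,\infty)$,
\begin{equation}\label{H}
m\le C_*\mu,\qquad P\le C_*\mu\,t,\qquad\|f\|_{L^\infty}\le C_*\mu\,t^{-3/2},\qquad\|b\|_{L^\infty}\le t^{-1/2}.
\end{equation}
Set $K=\mu^{2/5}$, $L=K\sqrt t$, $W=W_L$ and
$$Y(t)=\iint\tanh(z/L)\,\omega .$$
Then there are $c,C>0$, depending only on $C_*$, such that on $I$
\begin{align}
t\,Y'&\ge c\,K^{-2}W^2-C\mu^{4/5},\label{Y1}\\
0\le m-Y&\le C\mu^{1/14}\,W+C\mu^{34/35}.\label{Y2}
\end{align}
\end{prop}

\begin{proof}
The constants in this proof may depend on $C_*$. Let $\xi=z/L$ and $\chi=\tanh\xi$. Equality holds in \eqref{weight}, so
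$$tY'=t\iint(\partial_t\chi+\partial_z^2\chi)\,\omega+t\iint\partial_z\chi\;b^z\omega+t\iint\partial_z\chi\;u^z\omega=:\mathrm I+\mathrm{II}+\mathrm{III}.$$

\noindent\underline{Estimate of $\mathrm I$.} We have
$$\partial_t\chi=-\frac{\xi}{2t}\sech^2\xi,\qquad\partial_z^2\chi=-\frac2{L^2}\tanh\xi\,\sech^2\xi .$$
As $K\ge1$, it follows that $t|\partial_t\chi+\partial_z^2\chi|\lesssim e^{-3\xi/2}\min(1,\xi)$. For $r\le L$ we have $\xi\le z/r$, and the mass of $\{r>L\}$ is at most $P/L^2$. Thus
$$|\mathrm I|\lesssim W+\mu K^{-2}.$$

\noindent\underline{Estimate of $\mathrm{II}$.} Since $0\le\partial_z\chi\le1/L$, assumption \eqref{H} gives $|\mathrm{II}|\lesssim\mu K^{-1}$.

\medskip
\noindent\underline{Estimate of $\mathrm{III}$.} We apply \eqref{id1} with $a=\partial_z\chi=L^{-1}\sech^2\xi$. Since $|a'|\le2a/L$ and $a\le1/L$,
$$|a'u^ru^z|\le a\,\frac{(u^r)^2}r+\frac{r\,(u^z)^2}{L^3}.$$
Lemma \ref{BS} and \eqref{H} give $\|u\|_{L^2}^2\lesssim\mu^2t^{1/2}$. With Lemma \ref{axis}, we obtain
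$$\mathrm{III}\ge\frac t{2L}\int_0^\infty\sech^2(z/L)\,U^2\,dz-\frac t{L^3}\|u\|_{L^2}^2\ge2c\,\frac{W^2}{K^2}-C\frac{\mu^2}{K^3}.$$

We add the three estimates and use $CW\le cK^{-2}W^2+C'K^2$. This yields
$$tY'\ge cK^{-2}W^2-C\big(K^2+\mu K^{-1}+\mu^2K^{-3}\big),$$
which is \eqref{Y1} because $K=\mu^{2/5}$.

\medskip
\noindent\underline{Proof of \eqref{Y2}.} We have $0\le m-Y\le2\iint e^{-2\xi}\omega$. Let $0<\varepsilon\le1$ and cover $Q$ by three regions. The region $\{r>L\}$ contributes at most $C\mu K^{-2}$. The region $\{r\le L,\ z\ge\varepsilon r\}$ contributes at most $2W/\varepsilon$. For the remaining wedge we take $R=\varepsilon^{-1/5}\sqrt t$ and find
$$\iint_{\{z<\varepsilon r\}}\omega\le\frac P{R^2}+\|f\|_{L^\infty}\,\varepsilon R^3\lesssim\mu\,\varepsilon^{2/5}.$$
The choice $\varepsilon=\mu^{-1/14}$ gives \eqref{Y2}.
\end{proof}

\section{Proof of Theorem \ref{theo1}}\label{S4}

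If $(v,\rho)$ solves \eqref{B} with $\nu=\kappa=1$, then $(\nu v(\nu t,x),\nu^2\rho(\nu t,x))$ solves it with both coefficients equal to $\nu$. We may therefore take $\nu=\kappa=1$. Let $(\bar v,\bar\rho)$ be the classical solution with datum $(v^0,\rho^0)$ given by Proposition \ref{gwp}.

We fix $A\ge1$, to be taken large depending only on the datum, and we set
$$T=A^{-2},\qquad w(t)=A\Big(1+\log\frac Tt\Big)^5\quad\text{for }0<t\le T .$$
For $0<\tau\le t\le T$ we have $w(t)\le w(\tau)\le w(t)(1+\log\frac t\tau)^5$. In particular $w(t/2)\le14\,w(t)$. Moreover, for $a>0$ and $k=1,2$,
\begin{equation}\label{slow}
\tau^aw(\tau)^k+\int_0^t\sigma^{a-1}w(\sigma)^k\,d\sigma\le C_a\,t^aw(t)^k .
\end{equation}

\subsection{Approximate solutions}
Let $F\ge0$ be a smooth radial function supported in the unit ball, with $\int F\,dx=2\pi$. Given $t_0\in(0,T)$ and $M\ge0$, put $h=w(t_0)+1$ and
$$f_0(x)=M\,t_0^{-3/2}\Big[F\Big(\frac x{\sqrt{t_0}}-he_z\Big)-F\Big(\frac x{\sqrt{t_0}}+he_z\Big)\Big].$$
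Let $(v,\rho)$ be the classical solution on $[t_0,\infty)$ with
$$v(t_0)=v^0+V[f_0],\qquad\rho(t_0)=\rho^0+2f_0 .$$
It is axisymmetric without swirl and mirror symmetric.

Let $f$ and $\tilde\rho$ be the solutions of \eqref{TD} with drift $v$, with $\kappa=1$ and $S=0$, and with data $f_0$ and $\rho^0$ at time $t_0$. Then $\rho=2f+\tilde\rho$. The function $\Gamma=\zeta-\rho/2$ solves \eqref{Gamma}. Its datum $\Gamma(t_0)=\zeta^0-\rho^0/2$ is smooth, compactly supported and independent of $f_0$. We have
$$\zeta=f+g,\quad g=\Gamma+\tilde\rho/2,\qquad v=V[f]+b,\quad b=V[g].$$
Thus $f$ solves \eqref{feq}. It is odd in $z$, and the maximum principle in the half-space shows that $f\ge0$ for $z>0$. Section \ref{S3} therefore applies, and
\begin{equation}\label{init}
m(t_0)=M,\qquad P(t_0)\le Mt_0,\qquad Z(t_0)\le M(h+1)\sqrt{t_0}.
\end{equation}
For the zero datum, $\tilde\rho$, $g$ and $b$ all vanish.

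\subsection{A priori estimates}

\begin{prop}\label{apriori}
Let $A$ be large enough, depending only on $(v^0,\rho^0)$. Assume that $m\le w$ on $[t_0,T]$. Then on this interval, with absolute constants,
\begin{gather}
\|f\|_{L^p}\lesssim w\,t^{-\frac32(1-\frac1p)}\quad(1\le p\le\infty),\qquad P\lesssim w\,t,\qquad Z\lesssim w^2\sqrt t,\label{ap1}\\
\|V[f]\|_{L^p}\lesssim w\,t^{-\frac12(1-\frac3p)}\quad(2\le p\le\infty),\qquad\|\nabla V[f]\|_{L^2}\lesssim w\,t^{-\frac14}.\label{ap2}
\end{gather}
Moreover,
\begin{gather}
\|\tilde\rho\|_{L^1\cap L^\infty}+\|b\|_{H^1\cap L^\infty}\le C_0,\qquad\|b\|_{L^\infty}\le t^{-1/2},\label{ap3}\\
\|v(t)-\bar v(t-t_0)\|_{L^2}+\|\tilde\rho(t)-\bar\rho(t-t_0)\|_{L^2}\le C_0\,w(t)\,t^{1/4}.\label{ap4}
\end{gather}
\end{prop}

\begin{proof}
For $t\ge2t_0$, the bound on $\|f\|_{L^p}$ follows from \eqref{nash} applied from time $t/2$. For $t\le2t_0$, it follows from $\|f(t)\|_{L^p}\le\|f_0\|_{L^p}$ and $M\le w(t_0)\le14w(t)$.

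The $L^1$ and $L^\infty$ norms of $\Gamma$ and $\tilde\rho$ are bounded by $C_0$. Set
$$N=1+\|r^2\Gamma\|_{L^1}+\|r^2\tilde\rho\|_{L^1}.$$
The functions $|\Gamma|$ and $|\tilde\rho|$ are subsolutions of their respective equations. For an axisymmetric, rapidly decreasing function $G$ one has $\int r^2(\Delta+\frac2r\partial_r)G\,dx=0$ and $\int r^2\Delta G\,dx=4\int G\,dx$. Together with Lemma \ref{BS}, this gives
\begin{equation}\label{N}
N'\le C_0\big(1+\|v\|_{L^\infty}\big)N^{1/2},\qquad\|b\|_{H^1\cap L^\infty}\le C_0N^{1/2}.
\end{equation}

Suppose that $\|b\|_{L^\infty}\le A$ on an interval $[t_0,t_1]\subset[t_0,T]$. By \eqref{moments}, $P'\le5m+A^2P$ there. Since $A^2T=1$, Gronwall's inequality, \eqref{init} and \eqref{slow} yield $P\lesssim wt$. Lemma \ref{BS} then gives \eqref{ap2} on $[t_0,t_1]$. Hence
$$\int_{t_0}^{t_1}\|v\|_{L^\infty}\,dt\lesssim w(T)\sqrt T+AT\le2 .$$
By \eqref{N}, we get $\|b\|_{H^1\cap L^\infty}\le C_1$ on $[t_0,t_1]$, where $C_1$ depends only on the datum. This bound also holds at $t=t_0$. If $A\ge2C_1$, a continuity argument shows that we may take $t_1=T$. Since $A\le t^{-1/2}$, this proves \eqref{ap2} and \eqref{ap3}.

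We now have $\|v\|_{L^\infty}\lesssim wt^{-1/2}$, so the bound on $Z$ follows from \eqref{moments}, \eqref{init} and \eqref{slow}.

Finally, $\|V[f_0]\|_{L^2}\lesssim w(t_0)t_0^{1/4}$ and $\|\rho\|_{L^2}\le C_0wt^{-3/4}$. The first inequality of \eqref{stab} and \eqref{slow} give the bound on the velocity in \eqref{ap4}. The difference $\tilde\rho-\bar\rho(\cdot-t_0)$ vanishes at $t_0$ and solves \eqref{TD} with source $-(v-\bar v(\cdot-t_0))\cdot\nabla\bar\rho(\cdot-t_0)$. This gives the bound on the density.
\end{proof}

\subsection{Choice of the initial mass}

\begin{prop}\label{shoot}
Let $A$ be large enough, depending only on $(v^0,\rho^0)$. For every $t_0\in(0,T)$ there is $M>0$ such that
$$m(t)\le w(t)\quad\text{on }[t_0,T],\qquad m(T)\ge A/2 .$$
\end{prop}

\begin{proof}
Consider the function
$$\Theta(M)=\max_{t_0\le t\le T}\frac{m(t)}{w(t)} .$$
We first check that it is continuous. Let $M_n\to M$. By \eqref{stab}, the corresponding velocities satisfy $v_n\to v$ in $\mathcal C([t_0,T];L^2)$. The difference $f_n-f$ solves \eqref{TD} with drift $v_n$ and source $-(v_n-v)\cdot\nabla f$. Therefore
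$$\sup_{[t_0,T]}\|f_n-f\|_{L^1}\le4\pi|M_n-M|+\int_{t_0}^T\|v_n-v\|_{L^2}\|\nabla f\|_{L^2}\,dt\longrightarrow0 .$$
Since $\Theta(0)=0$ and $\Theta(M)\ge M/w(t_0)$, we can choose $M$ with $\Theta(M)=1$. Then $m\le w$ on $[t_0,T]$, and there is $t_*\in[t_0,T]$ such that
$$m(t_*)=w(t_*)=:\mu\ge A .$$

On $I=[\max(t_0,t_*/2),T]$ we have $w\le14\mu$. By Proposition \ref{apriori}, assumption \eqref{H} holds on $I$ with an absolute constant $C_*$. Let $K,L,W,Y$ be as in Proposition \ref{virial}. We claim that there is $t'\in I$ such that
\begin{equation}\label{good}
Y(t')\ge\mu-C\mu^{34/35}.
\end{equation}

Suppose first that $t_*\ge2t_0$. We divide \eqref{Y1} by $t$ and integrate over $[t_*/2,t_*]$. As $0\le Y\le14\mu$, we get
$$\int_{t_*/2}^{t_*}W^2\,\frac{dt}t\lesssim K^2\mu=\mu^{9/5}.$$
Hence $W(t')\lesssim\mu^{9/10}$ for some $t'\in[t_*/2,t_*]$. Now $m(t')\ge m(t_*)=\mu$ and $\frac1{14}+\frac9{10}=\frac{34}{35}$, so \eqref{good} follows from \eqref{Y2}.

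Suppose next that $t_*<2t_0$, and take $t'=t_0$. In the upper half-space, $f_0$ is supported where $z\ge w(t_0)\sqrt{t_0}\ge\mu\sqrt{t_0}$, so that $z/L\ge\mu^{3/5}$ on its support. Since $M\ge m(t_*)=\mu$, we obtain $Y(t_0)\ge\mu\tanh(\mu^{3/5})$. This implies \eqref{good}.

It remains to integrate \eqref{Y1} from $t'$ to $T$. As $t'\ge t_*/2$,
$$\log\frac T{t'}\le1+\log\frac T{t_*}=\Big(\frac\mu A\Big)^{1/5}.$$
We conclude that
$$m(T)\ge Y(T)\ge\mu-C\mu^{34/35}-C\mu^{4/5}\Big(\frac\mu A\Big)^{1/5}\ge\mu\big(1-CA^{-1/35}-CA^{-1/5}\big).$$
The constant $C$ is absolute, so the right-hand side is at least $A/2$ when $A$ is large.
\end{proof}

\subsection{Passage to the limit}
We keep $A$ fixed and let $t_0\to0$, choosing $M$ as in Proposition \ref{shoot}.

\medskip
\noindent\underline{Compactness.} Fix $a\in(0,T)$. By Proposition \ref{apriori}, the triple $X=(v,\rho,f)$ is bounded in $L^\infty(a,T;L^2\cap L^\infty)$, uniformly for $t_0<a$. The usual product estimates then give, for every $k\ge0$,
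$$\frac d{dt}\|X\|_{H^k}^2+\|\nabla X\|_{H^k}^2\le C\|X\|_{H^k}^2\qquad\text{on }[a,T],$$
with $C$ independent of $t_0$. By induction on $k$, the triple $X$ is bounded in every $H^k$ on compact subintervals of $(0,T]$, and so is $\partial_tX$.

Along a subsequence, $X$ therefore converges locally uniformly on $(0,T]\times\RR^3$, together with its space derivatives. We keep the same notation for the limit. The pair $(v,\rho)$ is a classical solution on $(0,T]$ with the same symmetries. By Fatou's lemma it satisfies $m\le w$ and \eqref{ap1}--\eqref{ap4}, now with $t_0=0$. This proves the two estimates stated in the theorem, and shows that $\rho\in L^1(0,T;L^1\cap L^2)$.

The uniform bounds on $P(T)$ and $Z(T)$ prevent any mass from escaping to infinity. Hence the limit also satisfies
\begin{equation}\label{massT}
m(T)\ge A/2 .
\end{equation}
We continue the solution for $t\ge T$ by Proposition \ref{gwp}.

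\medskip
\noindent\underline{The initial datum.} It suffices to consider $0\le s<\frac12$. Interpolating between \eqref{ap4} and the $H^1$ bounds in \eqref{ap2} and \eqref{ap3}, we get
$$\|v(t)-\bar v(t)\|_{H^s}\le C_0\,w(t)\,t^{\frac14-\frac s2}\longrightarrow0\qquad\text{as }t\to0 .$$
By \eqref{ap4}, $\tilde\rho(t)\to\rho^0$ in $L^2$. Since $f$ is odd in $z$, its Fourier transform satisfies, for $0<\delta<\frac12-s$,
$$|\widehat f(t,\xi)|\lesssim\min\big(m,|\xi|Z\big)\lesssim w(t)^2\big(|\xi|\sqrt t\big)^\delta .$$
The function $|\xi|^{2\delta}(1+|\xi|^2)^{s-2}$ is integrable on $\RR^3$, so $f(t)\to0$ in $H^{s-2}$.

Thus $(v,\rho)$ is a global regular Leray solution with datum $(v^0,\rho^0)$, and it belongs to $\mathcal C(\RR_+;H^s\times H^{s-2})$. The same bounds, used at $t=t_0$, show that $(V[f_0],2f_0)\to0$ in $H^s\times H^{s-2}$. This was asserted in Remark $(3)$ of the introduction.

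\medskip
\noindent\underline{Infinitely many solutions.} Denote by $(v_A,\rho_A)$ the solution just constructed, and let $B>A$. At time $B^{-2}$, we deduce from \eqref{massT}, \eqref{ap3} and $m\le w$ that
$$\|\rho_B(B^{-2})\|_{L^1}\ge4\pi B-C_0,\qquad\|\rho_A(B^{-2})\|_{L^1}\le8\pi A\Big(1+2\log\frac BA\Big)^5+C_0 .$$
If $A\ge C_0$ and $B/A$ exceeds a large absolute constant $\Lambda$, these two solutions are different. They also differ from $(\bar v,\bar\rho)$ for large $A$, since $\|\bar\rho(t)\|_{L^1}\le\|\rho^0\|_{L^1}$. The values $A=(2\Lambda)^k$, with $k$ large, give infinitely many distinct solutions. This proves Theorem \ref{theo1}. \qed

\begin{Rema}
For the zero datum, the energy released can be arbitrarily large. Indeed, the right-hand side of \eqref{energy} at time $T$ equals $\int z\rho(T)\,dx=8\pi Z(T)$. Splitting at $r=\delta^{-1/4}\sqrt T$ and using \eqref{ap1}, we see that the mass in $\{0<z<\delta\sqrt T\}$ is at most $CA\delta^{1/2}$. Hence $Z(T)\gtrsim A\sqrt T$ by \eqref{massT}.

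After rescaling, we obtain for each $\nu=\kappa>0$ and each large $A$ a solution starting from rest whose kinetic energy plus dissipated energy at time $1$ is at least $cA\nu^{5/2}$. In particular, regular Leray solutions obey no energy bound in terms of the datum, whether $\nu$ is fixed or tends to zero.
\end{Rema}

\section{Proof of Theorem \ref{theo2}}\label{S5}

In this section the constants may depend on $\nu$, $\kappa$, $T$, $(\bar v,\bar\rho)$ and $\sup_t\|\rho(t)\|_{L^1}$. Put
$$u=v-\bar v,\qquad\theta=\rho-\bar\rho,\qquad n(t)=\|\theta(t)\|_{L^1}.$$

\subsection{Critical bounds}
By \eqref{nash}, $\|\theta(t)\|_{L^2}\lesssim t^{-3/4}$. Since $u(t)\to0$ in $L^2$, the first inequality of \eqref{stab} gives
\begin{equation}\label{ucrit}
\|u(t)\|_{L^2}\lesssim t^{1/4}.
\end{equation}
The function $\theta$ solves \eqref{TD} with drift $v$ and source $S=-u\cdot\nabla\bar\rho$, and $\|S(t)\|_{L^1\cap L^2}\lesssim t^{1/4}$. Hence
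\begin{equation}\label{nmono}
n(t)\le n(\tau)+Ct^{5/4}\qquad\text{for }0<\tau<t .
\end{equation}
As $n$ is bounded, it follows that $n(t)$ has a finite limit $n_0$ when $t\to0$.

We also have
$$\|v\theta\|_{L^1}\le\|\bar v\|_{L^\infty}\|\theta\|_{L^1}+\|u\|_{L^2}\|\theta\|_{L^2}\lesssim t^{-1/2}.$$
Since $\theta(t)\to0$ in $\mathcal D'$, the equation for $\theta$ gives, for every $\psi\in\mathcal C_c^\infty(\RR^3)$,
\begin{equation}\label{weak}
\Big|\int\theta(t)\,\psi\,dx\Big|\lesssim t\,\|\Delta\psi\|_{L^\infty}+\sqrt t\,\|\nabla\psi\|_{L^\infty}+t^{5/4}\|\psi\|_{L^\infty}.
\end{equation}

\subsection{Cancellation of the mass}
We show that $n_0=0$. Assume on the contrary that $n_0>0$. Choose a smooth function $\chi\ge0$, supported in $\{|x|\le2\}$, with $\sum_{j\in\ZZ^3}\chi(x-j)=1$. For $K\ge1$ and $t$ small, set
$$\chi_j(x)=\chi\Big(\frac x{K\sqrt t}-j\Big),\qquad a_j^\pm=\int\chi_j\,\theta_\pm(t)\,dx,$$
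where $\theta_\pm$ are the positive and negative parts of $\theta$. We apply \eqref{weak} to finite sums $\psi=\sum\pm\chi_j$ and obtain
$$\sum_j|a_j^+-a_j^-|\le\frac CK+Ct^{5/4}.$$
Fix $K$ so that $C/K\le n_0/4$. Then, for all small $t$,
\begin{equation}\label{balance}
\sum_j\min(a_j^+,a_j^-)=\frac12\Big(n(t)-\sum_j|a_j^+-a_j^-|\Big)\ge\frac{n_0}4 .
\end{equation}

Let $\mathcal S$ be the solution operator of \eqref{TD}, with drift $v$ and no source, from time $t$ to time $2t$. We rescale parabolically so that this interval becomes $[0,1]$, with the origin at $jK\sqrt t$. The rescaled field $\bar v$ is bounded in $L^\infty$, and by \eqref{ucrit} the rescaled field $u$ is bounded in $L^2$. Both bounds are uniform in $t$ and $j$. Lemma \ref{overlap}, with $R=2K$, therefore gives $c>0$, independent of $t$ and $j$, such that
\begin{align*}
\big\|\mathcal S(\chi_j\theta(t))\big\|_{L^1}&=a_j^++a_j^--2\int\min\big(\mathcal S(\chi_j\theta_+(t)),\mathcal S(\chi_j\theta_-(t))\big)\,dx\\
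&\le a_j^++a_j^--2c\min(a_j^+,a_j^-).
\end{align*}
Summing over $j$, adding the contribution of the source and using \eqref{balance}, we find
$$n(2t)\le n(t)-\frac{c\,n_0}2+Ct^{5/4}.$$
Letting $t\to0$ gives a contradiction. Hence $n_0=0$.

\subsection{End of the proof}
Letting $\tau\to0$ in \eqref{nmono}, we get $n(t)\lesssim t^{5/4}$. Duhamel's formula and \eqref{nash} then give
$$\|\theta(t)\|_{L^2}\lesssim t^{-3/4}\,n(t/2)+t^{5/4}\lesssim t^{1/2}.$$
Thus $(u,\theta)(t)\to0$ in $L^2$ as $t\to0$. By \eqref{stab} and Gronwall's inequality, $u=0$ and $\theta=0$ on $[0,T]$. \qed

\begin{thebibliography}{99}

\bibitem{AHK} H. Abidi, T. Hmidi, S. Keraani, \emph{On the global regularity of axisymmetric Navier-Stokes-Boussinesq system}, Discrete Contin. Dyn. Syst. 29 (2011), 737--756.

\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier-Stokes equations}, Ann. of Math. 196 (2022), 415--455.

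\bibitem{BH} L. Brandolese, J. He, \emph{Uniqueness theorems for the Boussinesq system}, arXiv:1810.13154.

\bibitem{BM} L. Brandolese, S. Monniaux, \emph{Well-posedness for the Boussinesq system in critical spaces via maximal regularity}, arXiv:2012.02450.

\bibitem{BV} T. Buckmaster, V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier-Stokes equation}, Ann. of Math. 189 (2019), 101--144.

\bibitem{CI} D. Chae, O. Yu. Imanuvilov, \emph{Existence of axisymmetric weak solutions of the 3-D Euler equations for near-vortex-sheet initial data}, Electron. J. Differential Equations (1998), No. 26.

\bibitem{CY} Z. Chen, Z. Yin, \emph{Sharp non-uniqueness for the Boussinesq equation with fractional dissipation}, arXiv:2511.22023.

\bibitem{CDP} A. Cheskidov, M. Dai, S. Palasek, \emph{Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier-Stokes equations}, arXiv:2511.09556.

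\bibitem{CL} A. Cheskidov, X. Luo, \emph{Sharp nonuniqueness for the Navier-Stokes equations}, Invent. Math. 229 (2022), 987--1054.

\bibitem{CJ} K. Choi, I.-J. Jeong, \emph{On vortex stretching for anti-parallel axisymmetric flows}, arXiv:2110.09079.

\bibitem{Di} D. B. Dix, \emph{Nonuniqueness and uniqueness in the initial-value problem for Burgers' equation}, SIAM J. Math. Anal. 27 (1996), 708--724.

\bibitem{FS} H. Feng, V. \v Sver\'ak, \emph{On the Cauchy problem for axi-symmetric vortex rings}, Arch. Ration. Mech. Anal. 215 (2015), 89--123.

\bibitem{GS} Th. Gallay, V. \v Sver\'ak, \emph{Remarks on the Cauchy problem for the axisymmetric Navier-Stokes equations}, arXiv:1510.01036.

\bibitem{HHZ1} A. Hanachi, H. Houamed, M. Zerguine, \emph{On the global well-posedness of axisymmetric viscous Boussinesq system in critical Lebesgue spaces}, arXiv:2002.12617.

\bibitem{HHZ2} A. Hanachi, H. Houamed, M. Zerguine, \emph{Remarks on the global well-posedness of the axisymmetric Boussinesq system with rough initial data}, arXiv:2110.14208.

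\bibitem{HR1} T. Hmidi, F. Rousset, \emph{Global well-posedness for the Navier-Stokes-Boussinesq system with axisymmetric data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 1227--1246; arXiv:0912.1353.

\bibitem{HR2} T. Hmidi, F. Rousset, \emph{Global well-posedness for the Euler-Boussinesq system with axisymmetric data}, J. Funct. Anal. 260 (2011), 745--796.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, \emph{A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations}, arXiv:2611.06117.

\bibitem{HWY} T. Y. Hou, Y. Wang, C. Yang, \emph{Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation}, arXiv:2509.25116.

\bibitem{La} O. A. Ladyzhenskaya, \emph{Unique solvability in the large of the three-dimensional Cauchy problem for the Navier-Stokes equations in the presence of axial symmetry}, Zap. Nauchn. Sem. LOMI 7 (1968), 155--177.

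\bibitem{Le} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. 63 (1934), 193--248.

\bibitem{Na} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958), 931--954.

\bibitem{Se} J. Serrin, \emph{The initial value problem for the Navier-Stokes equations}, in: Nonlinear Problems, Univ. of Wisconsin Press, 1963, 69--98.

\bibitem{Su} S. Sulaiman, \emph{Inviscid limit for axisymmetric stratified Navier-Stokes system}, arXiv:1206.0993.

\bibitem{UY} M. R. Ukhovskii, V. I. Yudovich, \emph{Axially symmetric flows of ideal and viscous fluids filling the whole space}, J. Appl. Math. Mech. 32 (1968), 52--61.

\end{thebibliography}

\end{document}
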